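# The nonlinear Landau equation from Newton's laws in a dilute weak-coupling limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the nonlinear, spatially inhomogeneous Landau equation from a deterministic Hamiltonian particle system. The data may be large and far from equilibrium. Convergence holds on every time interval on which the Landau solution is regular, and for all times in the homogeneous case. For a screened Coulomb potential we obtain the Coulomb logarithm. For truncated potentials $r^{-s}$, $s>1$, we obtain the nonlinear Boltzmann equation without angular cutoff. As in Catapano's derivation of the linear Landau equation, the interaction range tends to zero much faster than the coupling. The proof combines the long-time Boltzmann–Grad theorem for a fixed potential, which we cite, with a new stability theorem for the Boltzmann equation that is uniform in the coupling.

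## 1. Introduction

Landau proposed in 1936 that a gas undergoing many weak collisions obeys $(\partial_t+v\cdot\nabla_x)F=c\,Q^{\rm Lan}(F)$, where
$$
Q^{\rm Lan}(g)(v)=\nabla_v\cdot\int_{\mathbb R^3}\frac{\Pi(v-v_*)}{|v-v_*|}\big(g(v_*)\nabla g(v)-g(v)\nabla g(v_*)\big)\,dv_*
$$
and $\Pi(w)$ is the orthogonal projection onto $w^\perp$. To our knowledge, this nonlinear equation has not been derived from Newton's laws on any positive time interval, in any scaling. The same is true of the nonlinear Boltzmann equation without cutoff. See [LB, §1] for an account of both problems.

### Best previous results

* **Nonlinear Landau equation.** There is a consistency result of Bobylev, Pulvirenti and Saffirio [BPS], and a result of Winter for a truncated hierarchy [Wi]. There are also derivations from stochastic Kac systems; see [FW].
* **Linear equations.** These have been derived for a particle in a random field or among fixed obstacles [KP, DP, DR], in a free gas [BL], and in an interacting gas at equilibrium. In the last setting Catapano [Ca] obtained the linear Landau equation, and Ayi [Ay] a linear non-cutoff Boltzmann equation.
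* **Linearized equations.** The strongest result is Le Bihan's [LB], which uses [LW]. It shows that the covariance of equilibrium fluctuations obeys the linearized Landau or non-cutoff Boltzmann equation. In both [Ca] and [LB], the inverse coupling is at most a power of $\log\log N$.
* **A fixed finite-range interaction.** Deng, Hani and Ma [DHM] derived the nonlinear Boltzmann equation from hard spheres, for as long as it has a solution with a Gaussian bound. This was extended to finite-range potentials in [OAI] and, independently, by Deng, Jiang and Wu [DJW].
* **Grazing limits of the Boltzmann equation.** These are known for renormalized solutions [AV], for homogeneous solutions [HY], and near a Maxwellian [DHYZ, HZ]. Removal of an angular cutoff is known locally in time [HJZ].

### What is new

We prove the nonlinear, far-from-equilibrium counterparts of all three cases in Le Bihan's theorem (Theorem 1).

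We take from [Ca] the idea of keeping the gas dilute, so that the Boltzmann equation of the weak potential can serve as an intermediate model. The two tools used there, comparison with the Gibbs measure and the Trotter–Kato theorem, are linear. We replace the first by the theorem of [OAI, DJW].

That theorem is conditional. Here it requires a classical Boltzmann solution with a Gaussian bound, for the exact scattering kernel, over a diverging number of mean free times. Standard local theory gives a lifespan that tends to zero, and the grazing results above do not supply such solutions for large data. Theorem 2 constructs them and proves that they converge. It needs no coercivity, no lower bound on the density, and no regularity of the cross-section.

### What is not proved

Our regime is $\varepsilon\le\varepsilon_0(\lambda)$, where $\varepsilon$ is the range and $\lambda\to0$ is the coupling. The function $\varepsilon_0$ is not explicit, because [OAI, DJW] do not quantify their dependence on the potential. The dense weak-coupling scaling ($\lambda=\varepsilon^{1/2}$, density $\varepsilon^{-3}$) and untruncated power laws remain open. The works [OAI, DJW] are recent preprints, and we use their main theorems as stated in Section 3. Theorem 2 does not depend on them.

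## 2. Setting and results

Write $D=\partial_t+v\cdot\nabla_x$ and $\langle v\rangle=(1+|v|^2)^{1/2}$.

**The potential.** Let $\Phi(x)=\phi(|x|)$ on $\mathbb R^3$. We assume the following.

**(H1)** $\phi\in C^2(0,\infty)$ vanishes on $[1,\infty)$. For some $s>0$, $|\phi^{(k)}(r)|\le Cr^{-s-k}$ for $k=0,1,2$. If $s\ge1$, then also $r^{s+1}\phi'(r)\to-s$ as $r\to0$.

**(H2)** Either $\Phi\in C^2(\mathbb R^3)$, or $\Phi\to+\infty$ at the origin. Moreover $\Phi$ is stable: $\sum_{i<j\le n}\Phi(x_i-x_j)\ge-Cn$ for all $n$ and all distinct points.

Every stable radial $C^2$ potential supported in the unit ball qualifies, with any $s<1$. The potential $r^{-s}(1-r)_+^3$ qualifies for every $s>0$. When $s\ge1$ it also satisfies the following optional condition.

**(H3)** $\phi$ is unbounded, $\phi'<0$ and $(r\phi)''\ge0$ on $(0,1)$, and $|\phi'(r)|\ge c(1-r)^n$ near $r=1$ for some $c>0$, $n\ge3$.

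**The scaling.** For a coupling $\lambda\in(0,\frac12]$, define the collision frequency $\kappa$ and the limit operator $Q_0$ by this table.

| | $\kappa$ | $Q_0$ |
|---|---|---|
| $s<1$ | $\lambda^{-2}$ | $c_\phi\,Q^{\rm Lan}$ |
| $s=1$ | $(\lambda^2\log(1/\lambda))^{-1}$ | $2\pi\,Q^{\rm Lan}$ |
| $s>1$ | $\lambda^{-2/s}$ | non-cutoff Boltzmann operator of $r^{-s}$ |

Here
$$
c_\phi=2\pi\int_0^1\Big(\int_0^1\frac bz\,\phi'\Big(\frac bz\Big)\frac{dz}{\sqrt{1-z^2}}\Big)^2b\,db .
$$

**The particles.** Call $f_0\in C^1(\mathbb R^6)$ *admissible* if $f_0\ge0$, $f_0\not\equiv0$, and for some $\gamma>0$
$$
[f_0]_\gamma:=\sum_{j\in\mathbb Z^3}\ \sup_{|x-j|\le1,\ v\in\mathbb R^3}e^{\gamma|v|^2}\big(f_0+|\nabla_xf_0|\big)<\infty .
$$
Put $\mu=\kappa\varepsilon^{-2}$. The number $N$ of particles and their initial states $z_i=(x_i,v_i)$ have the grand-canonical law
$$
\frac1{\mathcal Z}\frac{\mu^N}{N!}\prod_{i\le N}f_0(z_i)\prod_{i<j}\mathbf 1_{|x_i-x_j|>\varepsilon}\;dz_1\cdots dz_N .
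$$
They then follow Newton's equations
$$
\dot x_i=v_i,\qquad \dot v_i=-\frac\lambda\varepsilon\sum_{j\ne i}\nabla\Phi\Big(\frac{x_i-x_j}\varepsilon\Big).
$$
The correlation functions $f_k^{\varepsilon,\lambda}$ are defined by
$$
\int\psi\,f_k^{\varepsilon,\lambda}(t)=\mu^{-k}\,\mathbb E\sum_{i_1,\dots,i_k\ \rm distinct}\psi\big(z_{i_1}(t),\dots,z_{i_k}(t)\big).
$$

For $s=1$ the particles carry charges $e$ with $e^2=\lambda\varepsilon$, screened at distance $\varepsilon$. The scaling then reads $\mu e^4\log(\varepsilon/e^2)=1$, which displays the Coulomb logarithm. For $s>1$ it is the Boltzmann–Grad scaling for the effective diameter $\lambda^{1/s}\varepsilon$, with a range of $\lambda^{-1/s}\to\infty$ diameters.

**Collision operators.** Let $w=v-v_*$. Let $v',v_*'$ be the outgoing velocities of two-body scattering by $\lambda\Phi$ with impact vector $\mathbf b\perp w$. They are defined almost everywhere. Set
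$$
Q_\lambda(g,h)(v)=\kappa\int_{\mathbb R^3}\int_{|\mathbf b|<1}|w|\big(g(v_*')h(v')-g(v_*)h(v)\big)\,d\mathbf b\,dv_*=:Q_\lambda^+(g,h)-\nu(g)h .
$$
We use its standard weak form (see [OAI, §2]):
$$
\int Q_\lambda(g,g)\psi\,dv=\iint g(v)g(v_*)\,L_\lambda\psi\,dv\,dv_*,\qquad L_\lambda\psi=\pi\kappa|w|\int_0^1[\psi]\,b\,db. \tag{1}
$$
Here $[\psi]$ is the average of $\psi(v')+\psi(v_*')-\psi(v)-\psi(v_*)$ over the circle $|\mathbf b|=b$.

The operator $Q_0(g)$ has the same weak form, with an operator $L_0$ in place of $L_\lambda$. For $s>1$, by definition,
$$
L_0\psi=\pi|w|\int_0^\infty[\psi]\,b\,db,
$$
computed with the scattering of the potential $r^{-s}$. For $Q_0=c\,Q^{\rm Lan}$, integration by parts and symmetrization give
$$
L_0\psi=\frac{c}{2|w|}\Pi(w):\big(\nabla^2\psi(v)+\nabla^2\psi(v_*)\big)-\frac{2c}{|w|^3}\,w\cdot\big(\nabla\psi(v)-\nabla\psi(v_*)\big). \tag{2}
$$

**Regular solutions.** For $A,\beta>0$ let
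$$
\mathcal K(A,\beta)=\{g\in C^3(\mathbb R^3):\ |\nabla^kg|\le Ae^{-4\beta|v|^2}\text{ for }0\le k\le3\}.
$$
A *regular solution* on $[0,T]$ is a nonnegative $F\in C^1([0,T]\times\mathbb R^6)$ such that $DF=Q_0(F)$ and all the functions $F(t,x,\cdot)$ lie in one class $\mathcal K(A,\beta)$.

**Theorem 1 (derivation from Newton's laws).** *Assume (H1) and (H2). Let $F$ be a regular solution on $[0,T]$ with admissible initial datum $f_0$. There is a function $\varepsilon_0(\lambda)>0$ such that, for every $k\ge1$,*
$$
\lim_{\lambda\to0}\ \sup_{0<\varepsilon\le\varepsilon_0(\lambda)}\ \sup_{0\le t\le T}\big\|f_k^{\varepsilon,\lambda}(t)-F(t)^{\otimes k}\big\|_{L^1(\mathbb R^{6k})}=0 .
$$
*If (H3) also holds, $\varepsilon_0$ can be chosen to depend only on $\phi$.*

The cases $k=1,2$ give the law of large numbers: $\mu^{-1}\sum_i\psi(z_i(t))\to\int\psi F(t)$ in mean square, for every bounded measurable $\psi$.

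**Theorem 2 (grazing limit on the whole regular lifespan).** *Assume (H1), and let $F$ be as in Theorem 1. For all small $\lambda$, the problem*
$$
Df=Q_\lambda(f,f),\qquad f(0)=f_0 \tag{3}
$$
*has a nonnegative $C^1$ solution $f^\lambda$ on $[0,T]$ with constant mass. For some $\beta>0$, as $\lambda\to0$,*
$$
\sup_{t,x,v}e^{\beta|v|^2}|f^\lambda-F|\to0,\qquad\sup_t\|f^\lambda(t)-F(t)\|_{L^1}\to0 .
$$

The next two results concern the Landau equation and make no assumption on its solution.

**Corollary 3 (smooth data, short time).** *Assume (H1) and (H2) with $s\le1$. Let $f_0$ be smooth and admissible, with all derivatives of order at most $8$ bounded by $Ce^{-\gamma|v|^2}$ for some $\gamma>0$. Then a regular solution exists for some $T>0$, and Theorem 1 applies to it.*

For $s>2$, local regular solutions are provided in the same way by [AMUXY].

**Theorem 4 (homogeneous data, all times).** *Assume (H1) and (H2) with $s\le1$. Let $g_0(v)$ be a smooth probability density, with all derivatives of order at most $8$ bounded by $Ce^{-\gamma|v|^2}$ for some $\gamma>0$. Let $g$ be the global solution of $\partial_tg=Q_0(g)$, $g(0)=g_0$. Fix $\zeta\in C_c^\infty(\mathbb R^3;[0,1])$ equal to $1$ near the origin, and start the particles from $f_0=\zeta(\lambda x)g_0(v)$. There is $\varepsilon_0(\lambda)>0$ such that, for every $k$, every $T<\infty$ and every ball $\Omega\subset\mathbb R^3$,*
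$$
\lim_{\lambda\to0}\ \sup_{0<\varepsilon\le\varepsilon_0(\lambda)}\ \sup_{0\le t\le T}\big\|f_k^{\varepsilon,\lambda}(t)-g(t)^{\otimes k}\big\|_{L^1((\Omega\times\mathbb R^3)^k)}=0 .
$$

## 3. Results used from the literature

**Theorem A.** *Let $\Phi$ be a fixed radial potential that is $C^2$ away from the origin, vanishes outside the unit ball and satisfies (H2). Take $\lambda=\kappa=1$ in the definitions of the particle system and of (3). Let $f_0$ be an admissible probability density with $[f_0]_\gamma\le A$. Suppose (3) has a classical solution $f$ of unit mass on $[0,T]$, with $0\le f\le Ae^{-\gamma|v|^2}$.*

(i) [OAI, main theorem] *For every $k$, $\sup_{t\le T}\|f_k^{\varepsilon,1}(t)-f(t)^{\otimes k}\|_{L^1}\to0$ as $\varepsilon\to0$.*

(ii) [DJW, main theorem] *Under (H3), this error is at most $\varepsilon^\vartheta$ for $k\le|\log\varepsilon|$, once $\varepsilon$ is below a threshold depending only on $(\Phi,T,\gamma,A)$. The exponent $\vartheta>0$ depends only on the number $n$ in (H3).*

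For the potentials $r^{-s}(1-r)_+^3$ with $s\ge1$, either part alone gives the convergence in Theorem 1. For $s<1$ we rely on part (i).

The next two theorems are needed only for Corollary 3 and Theorem 4. The subscript "ul" denotes uniformly local Sobolev spaces.

**Theorem B** [HST, Theorem 1.1]. *If $f_0\ge0$ and $e^{\gamma\langle v\rangle^2}f_0\in H^8_{\rm ul}$, then for some $T>0$ the Landau equation has a unique solution $F\ge0$ with*
$$
e^{\gamma\langle v\rangle^2/2}F\in C([0,T];H^8_{\rm ul})\cap C^1([0,T];H^6_{\rm ul}).
$$

**Theorem C** [GS, Theorem 1.2 and the results collected in §2]. *If $0\le g_0\le Ce^{-\gamma|v|^2}$, the homogeneous Landau equation has a global classical solution. On each $[0,T]$ it is bounded by a Maxwellian, and it is the only bounded solution with finite mass and energy. Its derivatives are bounded on each $[t_0,T]$ with $t_0>0$.*

## 4. Two-body scattering

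From now on, constants $C$ do not depend on $\lambda$, while constants $C_\lambda$ may. If $s<1$, we increase $s$ so that $\frac23<s<1$. This preserves (H1) and changes neither $\kappa$ nor $Q_0$.

For relative speed $\rho=|w|$ and impact parameter $b\in(0,1)$, put
$$
a=\frac{4\lambda}{b^s\rho^2},\qquad U_b(\xi)=b^s\phi(b/\xi).
$$
By (H1),
$$
|U_b|+|\xi U_b'|+|\xi^2U_b''|\le C\xi^s. \tag{4}
$$
The relative position $y$ solves $\ddot y=-2\lambda\nabla\Phi(y)$. Regard $\xi=b/|y|$ as a function of the polar angle. Conservation of energy and angular momentum gives $(\xi')^2+\xi^2+aU_b(\xi)=1$. Hence the angle $\theta\in[0,\pi]$ between $w$ and $w'=v'-v_*'$ satisfies $\cos\theta=\cos\chi$, where
$$
\chi=\pi-2\int_0^{\xi_0}\frac{d\xi}{\sqrt{1-\xi^2-aU_b(\xi)}}. \tag{5}
$$
This holds whenever the first zero $\xi_0$ of the radicand is simple.

**Lemma 5.** *There is $a_0\in(0,1]$ such that $\chi=aX(b,a)$ for all $b\in(0,1)$ and $a\le a_0$. The function $X$ is $C^1$ in $a\in[0,a_0]$, and*
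$$
|X|+|\partial_aX|\le C,\qquad X(b,0)=-b^s\int_0^1\frac bz\,\phi'\Big(\frac bz\Big)\frac{dz}{\sqrt{1-z^2}} .
$$

*Proof.* We use a substitution of the kind used in [DP, DR]. Write $U=U_b$ and $V=\xi U'$. By (4), the functions $U$, $V$ and $\xi V'$ are bounded on $(0,2]$, uniformly in $b$. Choose $a_0$ so that $a_0|U|$ and $a_0|V|$ are at most $\frac14$ there. Then $z=\xi(1-aU)^{-1/2}$ satisfies
$$
\frac{d\log z}{d\log\xi}=1+\frac{aV}{2(1-aU)}\ge\frac56,\qquad 1-\xi^2-aU=(1-aU)(1-z^2),\qquad z(2)>1 .
$$
So $\xi_0<2$ is a simple zero, and $\xi\mapsto z$ maps $(0,\xi_0]$ bijectively onto $(0,1]$. Since $\pi=2\int_0^1(1-z^2)^{-1/2}dz$, formula (5) becomes $\chi=aX$ with
$$
X=\int_0^1\frac{2V}{2-2aU+aV}\bigg|_{\xi=\xi(z,a)}\frac{dz}{\sqrt{1-z^2}} .
$$
At fixed $z$, the derivative $\partial_a\log\xi=-U/(2-2aU+aV)$ is bounded. Hence the fraction in the integrand and its $a$-derivative are bounded. At $a=0$ we have $\xi=z$, which gives the formula for $X(b,0)$. ∎

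Decrease $a_0$ so that $a_0\sup|X|\le1$. Then $\theta=|\chi|\le a/a_0$ for $a\le a_0$. Put
$$
\sigma=\rho\cos\frac\theta2,\qquad q=\rho\sin\frac\theta2,\qquad\omega=\min(1,\rho a)^2+\min(1,a)^3 .
$$
Since $\theta\le\pi$ always, we have for all $a$
$$
\theta\le C\min(1,a),\qquad\min(1,q)\le C\min(1,\rho a). \tag{6}
$$

Call $(b,\rho)$ *soft* if $a\max(1,\rho)\le a_0$, and *hard* otherwise. For fixed $b$, the soft values of $\rho$ form a half-line $[\rho_b,\infty)$ with $\rho_b>0$. The definitions give
$$
\text{hard:}\quad\omega\ge a_0^3;\qquad\qquad\text{soft:}\quad0\le\rho-\sigma\le q\le1,\quad q^2+a^3\le C\omega. \tag{7}
$$

On the soft half-line $\sigma$ is $C^1$ in $\rho$, and
$$
\big|\partial_\rho(\rho^4-\sigma^4)\big|\le C\rho^3a^3. \tag{8}
$$
To see this, note that $E(\chi)=(1-\cos^4(\chi/2))/\chi^2$ is smooth and
$$
\rho^4-\sigma^4=(\rho^4a^2)\,X^2E(aX).
$$
The factor $\rho^4a^2=16\lambda^2b^{-2s}$ does not depend on $\rho$. The other factor has a bounded $a$-derivative, and $\partial_\rho a=-2a/\rho$. This proves (8).

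The cube in (8) matters. For $s\le1$, a bound with $a^2$ would lose a factor $\log(1/\lambda)$ in part (iii) of the next lemma.

**Lemma 6.** *The following bounds hold.*

(i) $\displaystyle\kappa\rho\int_0^1\min(1,\rho a)^2\,b\,db\le C(\rho+\rho^{-1})$.

(ii) $\displaystyle\int_0^1\min(1,a)^3\,b\,db\le C\min(1,\lambda/\rho^2)^{2/s}$.

(iii) *The function $n_\lambda(\rho)=\kappa\rho\int_0^1\omega\,b\,db$ satisfies $n_\lambda(\rho)\le C\rho$ for $\rho\ge1$, and $\int_0^1n_\lambda(\rho)\rho^2d\rho\le C$.*

*Proof.* Let $J_k(y)=\int_0^1\min(1,yb^{-s})^k\,b\,db$. This equals $\frac12$ for $y\ge1$. For $y\le1$,
$$
J_k(y)=\tfrac12y^{2/s}+y^k\int_{y^{1/s}}^1b^{1-ks}\,db .
$$
In each of the three cases of the table, this gives $\kappa J_2(\lambda)\le C$. Also $J_2(ty)\le\max(1,t^2)J_2(y)$, and taking $y=\lambda$, $t=4/\rho$ proves (i). Since $3s>2$, we have $J_3(y)\le C\min(1,y)^{2/s}$, which proves (ii).

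In all three cases $\kappa\lambda^2+\kappa\lambda^{2/s}\le C$. With (i) and (ii), this gives the bound on $n_\lambda$ for $\rho\ge1$. It also gives
$$
\int_0^1n_\lambda(\rho)\rho^2d\rho\le C+C\kappa\lambda^{2/s}\int_{\sqrt\lambda}^1\rho^{3-4/s}\,d\rho .
$$
The last integral is $O(\lambda^{2-2/s})$ for $s<1$, equals $\frac12\log(1/\lambda)$ for $s=1$, and is $O(1)$ for $s>1$. In each case the right side is bounded. ∎

## 5. A pointwise bound that is uniform in the coupling

The gain and loss terms of $Q_\lambda$ are each of size $\kappa\to\infty$. The next proposition bounds their difference uniformly, and it uses no derivative of the first argument.

**Proposition 7.** *Let $M(v)=e^{-\gamma|v|^2}$. Let $g$ be continuous with $|g|\le M$, and let $h=MH$ with $\|H\|_{C^2_b}\le1$. Then*
$$
|Q_\lambda(g,h)(v)|\le C\langle v\rangle M(v).
$$
*The constant is uniform in $\lambda$, and in $\gamma$ on compact subsets of $(0,\infty)$.*

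*Proof.* **Step 1: a symmetric representation.** Put $u=(w+w')/2$ and $p=(w'-w)/2$. Then
$$
v'=v+p,\quad v_*'=v-u,\quad v_*=v-u+p,\qquad u\perp p,\quad|u|=\sigma,\quad|p|=q .
$$
Scattering commutes with rotations. So at fixed $(b,\rho)$, averaging over the directions of $w$ and $\mathbf b$ amounts to taking $(u,p)=(\sigma e_1,qe_2)$, where $(e_1,e_2)$ is a uniformly distributed orthonormal pair. Denote this average by $\mathrm{Av}$, and let $d\Lambda=8\pi^2\kappa\rho^3b\,db\,d\rho$. Then
$$
Q_\lambda(g,h)(v)=\int\mathrm{Av}\big[g(v-u)h(v+p)-g(v-u+p)h(v)\big]\,d\Lambda. \tag{9}
$$
Since $u\perp p$,
$$
M(v-u)M(v+p)=M(v)M(v-u+p). \tag{10}
$$
The vector $u-p$ is uniformly distributed on the sphere of radius $\rho$.

Fix $v$, and put
$$
\bar g(r)=\mathrm{Av}\,g(v-re_1),\qquad P(\rho)=\mathrm{Av}\,M(v-\rho e_1)^{1/2}.
$$
We will prove that
$$
|Q_\lambda(g,h)(v)|\le CM(v)\int\omega\,P(\rho)\,d\Lambda. \tag{11}
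$$
This suffices. The integral in (11) equals $2\pi\int n_\lambda(|w|)M(v-w)^{1/2}dw$, which is at most $C\langle v\rangle$ by Lemma 6(iii).

We will also use the elementary bound
$$
\langle y\rangle^2M(y)\le CM(y')^{1/2}\qquad\text{for }|y-y'|\le2. \tag{12}
$$

**Step 2: hard collisions.** By (10), each of the two terms in (9) is bounded by $M(v)M(v-u+p)$. The average of this is at most $M(v)P(\rho)$. Since $\omega\ge a_0^3$ on the hard set, this part satisfies (11).

On the soft set we write the averaged integrand as
$$
\mathrm{Av}\big[g(v-u)\big(h(v+p)-h(v)\big)\big]+h(v)\big(\bar g(\sigma)-\bar g(\rho)\big). \tag{13}
$$

**Step 3: the first term of (13).** Let $\Psi(z)=M(v-u+z)H(v+z)$. By (10),
$$
g(v-u)\big(h(v+p)-h(v)\big)=M(v)\,\frac{g(v-u)}{M(v-u)}\,\big(\Psi(p)-\Psi(0)\big).
$$
The average is invariant under $e_2\mapsto-e_2$. So we may replace $\Psi(p)-\Psi(0)$ by $\frac12(\Psi(p)+\Psi(-p))-\Psi(0)$, which is bounded by $q^2\sup_{|z|\le1}|\nabla^2\Psi(z)|$.

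For $|z|\le1$, the point $v-u+z$ is within distance $2$ of $v-\rho e_1$, by (7). Hence (12) gives $|\nabla^2\Psi(z)|\le CM(v-\rho e_1)^{1/2}$. The first term of (13) is therefore bounded by $CM(v)q^2P(\rho)\le CM(v)\,\omega P(\rho)$.

**Step 4: the second term of (13).** This step is a version of the cancellation lemma of [ADVW], carried out at fixed impact parameter. Fix $b$, and write
$$
\rho^3=\sigma^3\partial_\rho\sigma+\tfrac14\partial_\rho(\rho^4-\sigma^4).
$$
The function $\sigma$ is $C^1$ on $[\rho_b,\infty)$ and tends to infinity. The substitution rule therefore gives
$$
\int_{\rho_b}^\infty\big(\bar g(\sigma)-\bar g(\rho)\big)\rho^3d\rho=\int_{\sigma(\rho_b)}^{\rho_b}\bar g(\rho)\rho^3d\rho+\frac14\int_{\rho_b}^\infty\bar g(\sigma)\,\partial_\rho(\rho^4-\sigma^4)\,d\rho .
$$
The first integral on the right runs over hard values of $\rho$, where $|\bar g(\rho)|\le P(\rho)\le C\omega P(\rho)$. In the second, $|\bar g(\sigma)|\le CP(\rho)$ by (12), and the derivative is bounded by $C\rho^3\omega$ by (7) and (8).

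So the right side is bounded by $C\int_0^\infty\omega P(\rho)\rho^3d\rho$. Multiply by $8\pi^2\kappa b\,|h(v)|$ and integrate in $b$. Since $|h|\le M$, this completes the proof of (11). ∎

The measure in (9) does not depend on $v$. Hence, for $C^1$ functions with Gaussian bounds on their values and first derivatives,
$$
\partial Q_\lambda(g,h)=Q_\lambda(\partial g,h)+Q_\lambda(g,\partial h) \tag{14}
$$
for any first derivative $\partial$ in $x$ or $v$.

## 6. Convergence of the collision operators

**Proposition 8.** *For $g\in\mathcal K=\mathcal K(A,\beta)$, the distribution $Q_0(g)$ is a Lipschitz function. It satisfies $|Q_0(g)|\le C\langle v\rangle e^{-3\beta|v|^2}$ and $\int Q_0(g)\,dv=0$. Moreover,*
$$
\delta(\lambda):=\sup_{g\in\mathcal K}\ \sup_v\ e^{2\beta|v|^2}\big|Q_\lambda(g,g)-Q_0(g)\big|\longrightarrow0\qquad(\lambda\to0).
$$

*Proof.* Fix $\psi\in C_c^\infty(\mathbb R^3)$. At fixed $w$ and $b$,
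$$
p=-\sin^2(\theta/2)\,w+\tfrac12\rho\sin\theta\;e,
$$
where $e$ is uniformly distributed on the unit circle of $w^\perp$. The mean of $p$ is $-q^2w/\rho^2$, and $|\nabla\psi(v)-\nabla\psi(v_*)|\le C_\psi\rho$. Taylor's formula therefore gives $|[\psi]|\le C_\psi\min(1,q)^2$. By (6) and Lemma 6(i),
$$
|L_\lambda\psi|\le C_\psi(\rho+\rho^{-1}). \tag{15}
$$
We next show that $L_\lambda\psi\to L_0\psi$ for fixed $v\ne v_*$.

**The case $s\le1$.** The mean of $e\otimes e$ is $\Pi(w)/2$. Hence
$$
[\psi]=\theta^2\Big(\frac{\rho^2}{16}\Pi(w):\big(\nabla^2\psi(v)+\nabla^2\psi(v_*)\big)-\frac14w\cdot\big(\nabla\psi(v)-\nabla\psi(v_*)\big)\Big)+O_{\rho,\psi}(\theta^3).
$$
Since $\kappa\lambda^{2/s}\to0$, Lemma 6(ii) shows that errors of size $\min(1,a)^3$ contribute $o(1)$ to $L_\lambda\psi$. This covers three things: the term $O(\theta^3)$, the whole region $a>a_0$, and the error in $\theta^2=a^2X(b,0)^2+O(a^3)$ for $a\le a_0$.

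With $b_\lambda=(4\lambda/(a_0\rho^2))^{1/s}$, we obtain
$$
\pi\kappa\int_0^1\theta^2\,b\,db=\frac{16\pi\kappa\lambda^2}{\rho^4}\int_{b_\lambda}^1X(b,0)^2b^{1-2s}\,db+o(1)\longrightarrow\frac{8c}{\rho^4}.
$$
For $s<1$ the constant is $c=c_\phi$, by Lemma 5. For $s=1$, dominated convergence gives $X(b,0)\to\int_0^1z(1-z^2)^{-1/2}dz=1$ as $b\to0$. The integral is then asymptotic to $\log(1/\lambda)$, so $c=2\pi$. In both cases the limit of $L_\lambda\psi$ is (2).

**The case $s>1$.** Put $b=\lambda^{1/s}\tilde b$. Then $\kappa b\,db=\tilde b\,d\tilde b$, and $a=4\tilde b^{-s}\rho^{-2}$ does not depend on $\lambda$. Fix $\tilde b$. By (H1), as $b\to0$,
$$
U_b'(\xi)=-\xi^{s-1}(b/\xi)^{s+1}\phi'(b/\xi)\longrightarrow s\xi^{s-1}\quad\text{uniformly on }(0,2].
$$
So the radicand in (5) converges in $C^1[0,2]$ to $1-\xi^2-a\xi^s$, whose derivative is negative on $(0,2]$.

It follows that $\xi_0$ converges to the zero of this limit. For small $b$ it is a simple zero, and the radicand at $\xi=\xi_0z$ is at least a fixed positive multiple of $1-z$ for $z\in[0,1]$. By dominated convergence in $z$, the angle $\chi$ converges to the deflection angle of the potential $r^{-s}$ at $(\tilde b,\rho)$.

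Finally, $|[\psi]|\le C_{\rho,\psi}\min(1,\tilde b^{-2s})$, which is integrable against $\tilde b\,d\tilde b$. Hence $L_\lambda\psi\to L_0\psi$.

**From weak to uniform convergence.** By (1), (15) and dominated convergence,
$$
\sup_{g\in\mathcal K}\Big|\int\big(Q_\lambda(g,g)-Q_0(g)\big)\psi\Big|\le A^2\iint e^{-4\beta(|v|^2+|v_*|^2)}|L_\lambda\psi-L_0\psi|\longrightarrow0. \tag{16}
$$
Proposition 7 with $\gamma=3\beta$, together with (14), gives
$$
|Q_\lambda(g,g)|+|\nabla Q_\lambda(g,g)|\le C\langle v\rangle e^{-3\beta|v|^2}\qquad(g\in\mathcal K).
$$
By (16), $Q_0(g)$ inherits these bounds.

Now take any $\lambda_n\to0$ and $g_n\in\mathcal K$. The functions $Q_{\lambda_n}(g_n,g_n)-Q_0(g_n)$ are uniformly bounded and uniformly Lipschitz, and they tend to zero as distributions. By the Arzelà–Ascoli theorem they tend to zero locally uniformly. The bound $C\langle v\rangle e^{-3\beta|v|^2}$ controls large $v$, so $\delta(\lambda)\to0$. The identity $\int Q_\lambda(g,g)\,dv=0$ passes to the limit. ∎

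## 7. Stability, uniformly in the coupling

Fix $T,\beta>0$, and set
$$
W(t,v)=\exp\big(-\beta(2-t/T)\langle v\rangle^2\big),\qquad\text{so that}\quad DW=\frac\beta T\langle v\rangle^2W .
$$
Time-dependent Gaussian weights are a standard device [AMUXY, HST]. Comparison arguments for the Boltzmann equation appear in [GPV, Si].

Let $I=[t_0,t_0+\tau]\cap[0,T]$. For continuous $h$ on $I\times\mathbb R^6$, put
$$
\|h\|_I=\sup\frac{|h|}W,\qquad\mathcal Th(t,x,v)=\int_{t_0}^th\big(t',x-(t-t')v,v\big)\,dt' .
$$
Since $W(t')=W(t)e^{-\beta(t-t')\langle v\rangle^2/T}$,
$$
\mathcal T(\langle v\rangle W)\le\min\Big(\tau\langle v\rangle,\frac T{\beta\langle v\rangle}\Big)W\le\sqrt{\tau T/\beta}\;W. \tag{17}
$$
By (10), $Q_\lambda^+(W,W)=\nu(W)W\le C\kappa\langle v\rangle W$. Therefore
$$
\|\mathcal TQ_\lambda^+(g,h)\|_I+\|\mathcal T(\nu(g)h)\|_I\le C\kappa\sqrt\tau\,\|g\|_I\|h\|_I. \tag{18}
$$
These operations preserve continuity, by dominated convergence in (9).

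**Lemma 9 (local existence at fixed $\lambda$).** *Suppose $f(t_0)$ is $C^1$, with $0\le f(t_0)\le A_1W(t_0)$ and $|\nabla_{x,v}f(t_0)|/W(t_0)$ bounded. If $\tau\le c(\kappa A_1)^{-2}$, where $c=c(\beta,T)>0$, then $Df=Q_\lambda(f,f)$ has a $C^1$ solution on $I$. It satisfies $0\le f\le2A_1W$ and $\|\nabla_{x,v}f\|_I<\infty$.*

*Proof.* Let $S$ be the free transport of the datum, so $\|S\|_I\le A_1$. By (18), the map $f\mapsto S+\mathcal TQ_\lambda(f,f)$ is a contraction of the ball $\|f\|_I\le2A_1$.

The same is true with $Q_\lambda(f,f)$ replaced by $Q_\lambda^+(|f|,|f|)-\nu(|f|)f$. The fixed point of this modified map is nonnegative, by an integrating factor along characteristics. It is therefore also the fixed point of the original map.

For small $c$, (14) and (18) show that the Picard iterates $f_n$ of the original map satisfy
$$
\|\nabla f_{n+1}\|_I\le\|\nabla S\|_I+\tfrac12\|\nabla f_n\|_I,
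$$
$$
\|\nabla(f_{n+1}-f_n)\|_I\le\tfrac12\|\nabla(f_n-f_{n-1})\|_I+C'\|f_n-f_{n-1}\|_I .
$$
Here $\nabla=\nabla_{x,v}$, and $C'$ does not depend on $n$. So the gradients converge. The equation then shows that $\partial_tf$ exists and is continuous. ∎

**Proposition 10 (stability).** *Given $A,\beta,T$, there is $K$, independent of $\lambda$, with the following property. Let $F\in C^1([0,T]\times\mathbb R^6)$ satisfy $F(t,x,\cdot)\in\mathcal K(A,\beta)$ for all $(t,x)$. Assume that $F(0)\ge0$ and that $|\nabla_xF(0)|/W(0)$ is bounded. Suppose that*
$$
R:=DF-Q_\lambda(F,F)\quad\text{satisfies}\quad|R|\le\eta W,\qquad0<\eta\le e^{-KT}.
$$
*Then (3), with datum $F(0)$, has a nonnegative $C^1$ solution $f$ on all of $[0,T]$, and*
$$
|f-F|\le\eta e^{Kt}W .
$$

*Proof.* The quotient $F/W$ is bounded in $C^2_b(\mathbb R^3_v)$, uniformly in $(t,x)$. Choose $A_1=A_1(A,\beta)$ with $|F|\le(A_1-1)W$. Proposition 7, with $\gamma\in[\beta,2\beta]$, gives a constant $C_1$ independent of $\lambda$ such that
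$$
|g|\le W\quad\Longrightarrow\quad|Q_\lambda(g,W)|+|Q_\lambda(g,F)|\le C_1\langle v\rangle W. \tag{19}
$$
Put
$$
C_2=2A_1C_1+2C_1+1,\qquad K=\frac{C_2^2T}{4\beta},\qquad B=\eta e^{Kt}W .
$$
Then $\eta W\le B\le W$, and
$$
DB=\Big(K+\frac\beta T\langle v\rangle^2\Big)B\ge C_2\langle v\rangle B. \tag{20}
$$

Suppose that $f$ has been constructed up to a time $t_0<T$, with $\nabla_{x,v}f/W$ bounded, and that $h=f-F$ satisfies $|h|\le B$. This holds for $t_0=0$. We extend these properties to $I$, for a step $\tau>0$ that may depend on $\lambda$ and $\eta$ but not on $t_0$. Finitely many steps then finish the proof.

Since $f(t_0)\le A_1W(t_0)$, Lemma 9 extends $f$ to $I$ with $0\le f\le2A_1W$. Then $|Dh|\le C_\lambda\langle v\rangle W$ on $I$. The function $B$ increases in $t$ and does not depend on $x$. So (17) gives, for small $\tau$,
$$
|h|\le B+C_\lambda\sqrt\tau\,W\le2B\quad\text{on }I .
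$$

We now improve $2B$ to $B$. The equation for $h$ is
$$
Dh=Q_\lambda(f,h)+Q_\lambda(h,F)-R .
$$
By (19) and (20),
$$
Q_\lambda(f,B)+|Q_\lambda(h,F)|+|R|\le C_2\langle v\rangle B\le DB .
$$
Hence each of the two functions $y=\pm h-B$ satisfies $y(t_0)\le0$ and $Dy\le Q_\lambda(f,y)$. Since $f\ge0$, we have $\nu(f)\ge0$ and
$$
Dy+\nu(f)y\le Q_\lambda^+(f,y_+).
$$
Integration along characteristics gives $y_+\le\mathcal TQ_\lambda^+(f,y_+)$. By (18),
$$
\|y_+\|_I\le2CA_1\kappa\sqrt\tau\,\|y_+\|_I .
$$
For small $\tau$ this forces $y_+=0$, that is, $|h|\le B$ on $I$. ∎

## 8. Proofs of the main results

### Proof of Theorem 2

Decrease $\beta$ so that $F(t,x,\cdot)\in\mathcal K(A,\beta)$ and $[f_0]_{2\beta}<\infty$. By Proposition 8,
$$
|DF-Q_\lambda(F,F)|\le\eta W,\qquad\eta=e^{2\beta}\delta(\lambda)+\lambda\to0 .
$$
For small $\lambda$, Proposition 10 gives a solution $f^\lambda$ on $[0,T]$ with
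$$
|f^\lambda-F|\le\eta e^{KT}e^{-\beta|v|^2}. \tag{21}
$$

We next check that mass is conserved. Let $G$ be $f^\lambda$ or $F$. Both $G$ and $DG$ have Gaussian bounds in $v$, uniformly in $(t,x)$, and $\int DG\,dv=0$. For $L\ge1$ put $m_L(t)=\iint e^{-\langle x\rangle/L}G\,dx\,dv$. Then
$$
m_L'=\iint\big(v\cdot\nabla_xe^{-\langle x\rangle/L}\big)G\,dx\,dv .
$$
Splitting this integral at $|v|=\sqrt L$ gives
$$
|m_L'|\le L^{-1/2}m_L+CL^2e^{-\beta L/2}.
$$
Apply Gronwall's lemma and let $L\to\infty$. This gives $\iint G(t)=\iint f_0$.

Since $f^\lambda(t)$ and $F(t)$ are nonnegative and have equal mass, (21) implies
$$
\|f^\lambda(t)-F(t)\|_{L^1}=2\iint(F-f^\lambda)_+\le2\iint\min\big(F(t),\eta e^{KT}\big).
$$
By Scheffé's lemma, $t\mapsto F(t)$ is continuous in $L^1$. So the right side is continuous in $t$, and it decreases to zero as $\eta\downarrow0$. By Dini's theorem the convergence is uniform on $[0,T]$. ∎

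### Proof of Theorem 1

Fix a small $\lambda$. Let $m=\iint f_0$ and $\ell=\sqrt{\kappa m}$. Change units by
$$
x=\ell\tilde x,\qquad t=\ell\tilde t,\qquad\varepsilon=\ell\tilde\varepsilon,\qquad\tilde f(\tilde t,\tilde x,v)=\frac{\ell^3}m\,f^\lambda(\ell\tilde t,\ell\tilde x,v).
$$
In the new units:

* Newton's equations keep their form, with potential $\lambda\Phi$ and range $\tilde\varepsilon$.
* We have $\mu f_0\,dx\,dv=\tilde\varepsilon^{-2}\tilde f(0)\,d\tilde x\,dv$, and $\tilde f(0)$ is an admissible probability density.
* Since $\kappa m/\ell^2=1$, the function $\tilde f$ solves the Boltzmann equation of $\lambda\Phi$ with collision frequency $1$ on $[0,T/\ell]$.

By Theorem 2, $\tilde f$ is classical and nonnegative, has unit mass, and has a Gaussian bound. So Theorem A(i) applies to the fixed potential $\lambda\Phi$. Returning to the original units multiplies the $L^1$ error by $m^k$. Thus
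$$
\lim_{\varepsilon\to0}\ \sup_{t\le T}\big\|f_k^{\varepsilon,\lambda}(t)-f^\lambda(t)^{\otimes k}\big\|_{L^1}=0\qquad\text{for every }k. \tag{22}
$$
Choose $\varepsilon_0(\lambda)\le\lambda^3$ so that the error in (22) is at most $\lambda$ for all $\varepsilon\le\varepsilon_0(\lambda)$ and all $k\le1/\lambda$. For these $\varepsilon$ and $k$,
$$
\big\|f_k^{\varepsilon,\lambda}(t)-F(t)^{\otimes k}\big\|_{L^1}\le\lambda+km^{k-1}\|f^\lambda(t)-F(t)\|_{L^1}.
$$
By Theorem 2 the right side tends to zero, uniformly in $t$.

Now assume (H3). We show that $\varepsilon_0$ can be chosen independently of $F$. By Lemma 9, applied from time $T$ with $\beta/2$ in place of $\beta$, the solution $f^\lambda$ extends to $[0,T+c\kappa^{-2}]$ with $f^\lambda\le Ce^{-\beta|v|^2/2}$. Here $c$ and $C$ do not depend on $\lambda$.

Both $\kappa$ and $\ell$ tend to infinity and grow at most like powers of $1/\lambda$. Hence, once $\lambda$ is small enough depending on $F$, the function $\tilde f$ satisfies the hypotheses of Theorem A with the following parameters: $\gamma=\lambda$, $A=e^{1/\lambda}$, and a final time that is at least $T/\ell$ and lies in $e^{-1/\lambda}\mathbb N\cap(0,1]$.

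For each $\lambda$ this is a finite list of parameters, and the list does not depend on $F$. Let $\varepsilon_0(\lambda)$ be the minimum of $\lambda^3$ and the corresponding thresholds in Theorem A(ii). Since $\tilde\varepsilon\le\varepsilon$, for fixed $k$ and small $\lambda$ the error in (22) is at most $m^k\lambda^{3\vartheta}$ whenever $\varepsilon\le\varepsilon_0(\lambda)$. The conclusion follows as before. ∎

### Proof of Corollary 3

Apply Theorem B with $\gamma/2$ in place of $\gamma$. In six dimensions, $H^8_{\rm ul}\subset C^4_b$ and $H^6_{\rm ul}\subset C_b$. So the solution is regular. ∎

### Proof of Theorem 4

Fix $T$. By uniqueness, the local solution of Theorem B with datum $g_0$ does not depend on $x$, and it coincides with the solution $g$ of Theorem C. Hence on $[0,T]$ the function $g$ is $C^1$, bounded in $C^4_b(\mathbb R^3)$, and bounded by a Maxwellian. The interpolation inequality
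$$
\|\nabla^kg\|_\infty\le C\|g\|_\infty^{1-k/4}\|g\|_{C^4}^{k/4},
$$
applied on unit balls, shows that $g(t)\in\mathcal K(A,\beta)$ on $[0,T]$ for some $A,\beta>0$.

Define
$$
F^\lambda(t,x,v)=\zeta(\lambda x)\,g\big(\zeta(\lambda x)t,v\big).
$$
Then $F^\lambda(t,x,\cdot)\in\mathcal K(A,\beta)$ and $F^\lambda(0)=f_0$. Since $Q_0$ is quadratic, $\partial_tF^\lambda=Q_0(F^\lambda)$. Proposition 8 gives $|\partial_tg|\le C\langle v\rangle e^{-3\beta|v|^2}$, so $|v\cdot\nabla_xF^\lambda|\le C\lambda W$. Therefore
$$
|DF^\lambda-Q_\lambda(F^\lambda,F^\lambda)|\le C(\delta(\lambda)+\lambda)W .
$$
By Proposition 10 there is $\lambda_T\in(0,1/T]$ such that, for $\lambda\le\lambda_T$, problem (3) has a nonnegative $C^1$ solution on $[0,T]$ with
$$
|f^\lambda-F^\lambda|\le C(\delta(\lambda)+\lambda)e^{-\beta|v|^2}.
$$
Its mass is constant, by the argument in the proof of Theorem 2. So (22) holds, by the same change of units.

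For small $\lambda$ we have $F^\lambda=g$ on $[0,T]\times\Omega\times\mathbb R^3$. Hence $(f^\lambda)^{\otimes k}\to g^{\otimes k}$ in $L^1((\Omega\times\mathbb R^3)^k)$, uniformly on $[0,T]$.

For each $\lambda$, only finitely many integers $T$ satisfy $\lambda\le\lambda_T$. Choose $\varepsilon_0(\lambda)$ so that the error in (22) is at most $\lambda$ for all these $T$, all $k\le1/\lambda$ and all $\varepsilon\le\varepsilon_0(\lambda)$. This one function works for every $k$, $T$ and $\Omega$. ∎
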